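\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\N{\mathcal N}
\def\D{\mathcal D}
\def\U{\mathcal U}
\def\OO{\mathcal O}
\def\St{\mathfrak S}
\def\cc{\mathfrak c}
\def\sd{\mathbf s}
\def\wG{\widehat G}
\def\d{\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\begin{center}
{\huge\bf Cluster structures on Stokes manifolds\\[4pt] of reductive groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\bf Abstract\end{center}
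We construct log-canonical coordinates on the Stokes manifolds of an arbitrary complex reductive group, possibly disconnected, on a surface of arbitrary genus. The boundary circles carry arbitrary positive braids. All but one of them may carry partial flags, and no flags are assumed to be in general position. On each connected component, all the resulting charts are seeds of a single mutation class, and the wild mapping class group preserves these classes. When the Stokes data have no automorphisms, the ring of regular functions is the upper cluster algebra. The results apply to polynomial connections with degenerate leading term, to Ugaglia's space in every Lie type, and to character varieties with non-maximal punctures.

\tableofcontents

\section{Introduction and results}

Solutions of the Painlev\'e equations and of their higher analogues are labelled by the monodromy and Stokes data of a linear ODE. Flaschka and Newell \cite{FN} found, in rank two, that the passage to these data is a canonical transformation. Ugaglia \cite{Ug} treated the systems attached to Frobenius manifolds, and the general symplectic theory is due to Boalch \cite{Bo1,Bo2} and Boalch--Yamakawa \cite{BY}. The brackets are nonlinear, and one wants coordinates in which they become constant.

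Bertola and Tarricone \cite{BT} gave such coordinates for polynomial $sl_2$ connections. They attached a log-canonical chart to each triangulation of a polygon and showed that flips act as cluster mutations. They also treated Ugaglia's bracket (compare \cite{CS}), and proposed to extend the construction to higher rank, to additional Fuchsian poles and to symmetric reductions. The underlying question is whether Stokes manifolds in general carry a canonical cluster structure.

Much is known for complete flags in general position. Fock--Goncharov \cite{FG1} and Goncharov--Shen \cite{GS} constructed cluster structures on moduli of framed local systems. Stokes data were brought into this picture in \cite{STWZ} and by Goncharov--Kontsevich \cite{GK}, who obtain birational cluster charts, also for general groups, by inserting braids into a triangulation by generic triples of flags. Braid varieties are cluster varieties by \cite{CGGLSS,GLS}. The extension of that theory to surfaces with arbitrary wild singularities is raised as a problem in Casals' survey \cite{Ca}.

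Less is known for partial flags, which appear whenever a local monodromy has repeated eigenvalues; see the discussion in \cite{GLPY}. For tame $GL_n$ character varieties with one regular puncture, Mellit \cite{Me} constructed a cell decomposition on whose cells the symplectic form is log-canonical. That decomposition depends on a choice of generators of the fundamental group.

We treat all these situations together. The Stokes manifold is defined in Section \ref{secsymp} as the moduli space of Stokes data, with formal framings, that have no automorphisms. Our main result is the following; the precise statement is Theorem \ref{main}.

\medskip
\noindent{\bf Theorem.}\ {\it
Consider the Stokes manifold of a complex reductive group, not necessarily connected, on a surface where at least one boundary circle carries complete flags. Each of its connected components has a canonical mutation class of seeds, in which the symplectic form is log-canonical. The wild mapping class group preserves these classes. If none of the Stokes data has a nontrivial automorphism, the ring of regular functions of each component is its upper cluster algebra.}
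\medskip

The last hypothesis holds as soon as one pole has an irregular type whose centralizer is a torus, whatever its ramification and number of levels. In the tame case the rings agree away from explicit resonances.

\paragraph{Detailed description of results.}
Section \ref{secsymp} defines the manifolds and their two-form; its nondegeneracy is proved in Appendix \ref{app}. In Sections \ref{secpat} and \ref{seccomp} we cut the surface into polygons and triangulate them. On each edge we impose the relative position of flags \emph{that is generic on the given component}, which may be far from the open Bruhat cell. This produces a torus. In Section \ref{secseed} we read a seed from the divisors that the torus misses.

The main step is Section \ref{secflip}. Every change of choices, including those made at partial flags, is reduced to the flip of a quadrilateral governed by four points of a projective line. Nondegeneracy of the two-form excludes the bad configurations of these points. No identity in a group of rank two is used, so the proof is the same in all Lie types. Section \ref{secex} contains examples.

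Several ingredients come from earlier work. The strata are variants of those of Deodhar \cite{De}. The computation of the two-form follows \cite{BK,Me}. Reading a seed from the two-form and the boundary divisors of a Deodhar torus is the method of \cite{GLS}, and our flip extends one of the moves on double braid words used there. The geometric description of mutations is that of \cite{GHK,HK}.

\section{Symplectic structure on Stokes data}\label{secsymp}

Let $\wG$ be a complex linear algebraic group whose identity component $G$ is reductive. Fix a nondegenerate $\wG$-invariant symmetric form $\langle\,,\rangle$ on $\mathfrak g$ that is rational and positive definite on the cocharacters of a maximal torus.

\begin{defn}
A \emph{boundary datum} consists of a Levi subgroup $L\subset G$, parabolic subgroups $P_1,\dots,P_n$ ($n\ge1$) with Levi factor $L$, and an element $\nu\in\wG$ that normalizes $L$ and centralizes $L'=[L,L]$. It is \emph{full} if $L$ is a maximal torus, and \emph{partial} otherwise.
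\end{defn}

Put $P_0=\nu^{-1}P_n\nu$, and let $U_i$ be the unipotent radical of $P_i$. Let $Z$ be the identity component of the group of $\nu$-fixed central elements of $L$. For a full datum, the relative positions of consecutive $P_i$ spell a positive braid, and every positive braid occurs.

\paragraph{The Stokes manifold.}
Let $\Sigma$ be a compact connected oriented surface of genus $g$, with a datum on each of its $m$ boundary circles. \emph{We assume throughout that at least one datum is full.} On each circle mark points $p_1,\dots,p_n=p_0$, and call the interval from $p_i$ to $p_{i+1}$ the $i$-th segment, $0\le i<n$.

A \emph{Stokes local system} is a $\wG$-local system on $\Sigma$ with a flat frame $\varphi_i$ on each segment, subject to the following conditions. The jump between the frames at $p_i$ is an element $S_i\in U_i$ for $0<i<n$. The jump at $p_n$ is $S_nh$, with $S_n\in U_n$ and \emph{formal monodromy} $h\in Z\nu$. The isomorphism classes form the affine variety $\N$ of solutions of
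\begin{equation}\label{rel}
\prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}\ \prod_{j=1}^m C_j\,S_{j,1}\cdots S_{j,n_j}h_j\,C_j^{-1}=1,\qquad a_i,b_i,C_j\in\wG,\quad C_1=1.
\end{equation}
On each circle we allow the changes of frames
\begin{equation}\label{gauge}
\varphi_i\mapsto\varphi_i\,l\,u_i,\qquad l\in L',\quad u_i\in U_i\cap U_{i+1},
\end{equation}
with $l$ independent of $i$. Together they form a connected group $H$. It preserves $h$. It also preserves the parabolic subgroup $F_i$ at $p_i$ that reads $P_i$ in the frame $\varphi_{i-1}$. In the frame $\varphi_i$, the pair $(F_i,F_{i+1})$ reads $(P_i,P_{i+1})$.

An element of a stabilizer is an automorphism of the local system, so it is determined by its value on one segment of a full circle. Stabilizers are therefore unipotent, hence connected. Thus the locus $\N^\circ$ where they are trivial is open. The \emph{Stokes manifold} is the algebraic space
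\[
\St=\N^\circ/H .
\]
If a full datum has two consecutive opposite Borel subgroups, then $\N^\circ=\N$.

\paragraph{The two-form.}
For $\wG$-valued functions on a smooth affine variety with coordinate ring $R$, put
\[
(g_1|g_2)=\tfrac12\langle g_1^{-1}\d g_1\wedge \d g_2\,g_2^{-1}\rangle .
\]
This is a group cocycle. It defines a central extension of $\wG(R)$ by $\Omega^2_R$, with a section $\sigma$. The product $\sigma(g_1)\cdots\sigma(g_k)$ differs from $\sigma(g_1\cdots g_k)$ by
\begin{equation}\label{bar}
(g_1|\cdots|g_k)=\tfrac12\sum_{a<b}\langle\theta_a\wedge\theta_b\rangle,\qquad \theta_a=\Ad_{g_1\cdots g_{a-1}}(\d g_a\,g_a^{-1}).
\end{equation}
We use three immediate properties:
\begin{enumerate}
\item[(i)] $(g_1|g_2)=0$ if $g_1$ or $g_2$ is constant;
\item[(ii)] $(g_1|g_1^{-1})=0$;
\item[(iii)] if all $g_a$ lie in a fixed parabolic subgroup, \eqref{bar} depends only on their Levi parts.
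\end{enumerate}

\begin{defn}
The two-form $\omega$ is $(g_1|\cdots|g_N)$, where $g_1,\dots,g_N$ are the successive letters of the word \eqref{rel}.
\end{defn}

This form is intrinsic. Applying $\sigma$ to the boundary jumps lifts a family of Stokes local systems to the central extension along $\partial\Sigma$; note that $(S_n|h)=0$. Then $\omega$ is the obstruction, in $H^2(\Sigma,\partial\Sigma;\Omega^2_R)=\Omega^2_R$, to extending this lift over $\Sigma$. It can therefore be computed from any cell decomposition, as in \cite{BK,BT}. Take a graph that cuts $\Sigma$ into discs and reaches $\partial\Sigma$ by one ray at each marked point. Choose a frame on every face, using $\varphi_i$ along the boundary. Then
\begin{equation}\label{vertex}
\omega=\sum_{\text{vertices}}(g_1|\cdots|g_k),
\end{equation}
where $g_1,\dots,g_k$ are the successive jumps around an interior vertex.

The boundary lift is unchanged, up to isomorphism, by a transformation \eqref{gauge} with coefficients in $R$. Indeed, by (i) and (iii) the discrepancy at a marked point is $(l^{-1}|t|l)$ with $t\in Z(R)$. This vanishes by (ii), since $\mathfrak z\perp\mathfrak l'$. Hence $\omega$ descends to $\St$.

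\begin{prop}\label{symp}
The space $\St$ is smooth, and $\omega$ is nondegenerate on it.
\end{prop}

The proof is in Appendix \ref{app}. That $\omega$ is closed will follow from Proposition \ref{torus}.

\paragraph{The wild mapping class group.}
The following operations give isomorphisms of Stokes manifolds preserving $\omega$.
\begin{enumerate}
\item[(W1)] Transport by an orientation-preserving diffeomorphism of $\Sigma$, and conjugation of a datum by an element of $\wG$.
\item[(W2)] \emph{Rotation}: replace $(P_1,\dots,P_n)$ by $(P_2,\dots,P_n,\nu P_1\nu^{-1})$, and the frame $\varphi_0$ by $\varphi_0h^{-1}$.
\item[(W3)] \emph{Refinement}: between $P_i$ and $P_{i+1}$ insert a parabolic $P'=LU'$ containing $P_i\cap P_{i+1}$, with jump $1$.
\end{enumerate}
For (W2), note that $(S_n|h)=(h|S_1)=0$. For (W3), every root of $U'$ is a root of $U_i$ or of $U_{i+1}$. Hence $(U_i\cap U')\times(U'\cap U_{i+1})$ acts transitively on the new jump, with stabilizer $U_i\cap U_{i+1}$.

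A braid move is a composition of refinements and their inverses. By the \emph{wild mapping class group} we mean the group of automorphisms of $\St$ obtained by composing (W1)--(W3) and their inverses. These are the changes undergone by the Stokes filtrations when the curve and the irregular types are deformed admissibly \cite{Bo2}.

\section{The cluster structure}\label{seccluster}

Fix a connected component $\cc$ of $\St$. The closure $\N_\cc$ of its preimage is an irreducible component of $\N$. The $\wG/G$-covering of $\Sigma$ is constant along $\N_\cc$. Over each disc in $\Sigma$ we fix one sheet of this covering and use only the frames above it; they form a $G$-torsor.

A \emph{torus} is a variety isomorphic to $(\C^\times)^d$, and a \emph{unit} is an invertible regular function. A two-form is \emph{log-canonical} if it is a $\mathbb Q$-linear combination of forms $\dlog u\wedge\dlog u'$, with $u,u'$ units.

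\subsection{Triangulations and strata}\label{secpat}

\paragraph{Flags.}
A \emph{flag} is a Borel subgroup of $G$. We write $\delta(A,B)$ for the relative position of two flags, an element of the Weyl group. A \emph{panel} is the projective line of flags contained in a parabolic subgroup of semisimple rank one. A \emph{gallery} is a sequence of flags in which consecutive terms are equal or lie in a common panel. Repetitions are ignored when we call a gallery minimal. We use the following standard facts (see \cite{AB} for the combinatorics).
\begin{enumerate}
\item[(F1)] For each reduced word of $\delta(A,B)$ there is a unique minimal gallery of that type from $A$ to $B$. Its stabilizer $A\cap B$ is connected and solvable, and contains a maximal torus.
\item[(F2)] Let $F$ be a parabolic subgroup and $A$ a flag. The \emph{gate} $A_F=(A\cap F)R_u(F)$ is a flag in $F$. For every flag $B\subset F$ we have $\delta(A,B)=\delta(A,A_F)\delta(A_F,B)$, and the lengths add.
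\item[(F3)] Let $\pi,\pi'$ be panels of types $s,t$, and let $w$ be the shortest position between their flags. If $sw\ne wt$, there are $A_0\in\pi$ and $B_0\in\pi'$ such that $\delta(A,B)=s^{[A\ne A_0]}\,w\,t^{[B\ne B_0]}$, where a bracket is $1$ if its condition holds and $0$ otherwise. If $sw=wt$, the panels are \emph{parallel}: taking gates identifies them, and $\delta(A,B)$ is $w$ if $A=B$ under this identification and $sw$ otherwise.
\end{enumerate}
If $B,B'$ lie in one panel, the $G$-orbit of a triple $(A,B,B')$ is determined by its three relative positions. Indeed, by (F2) the stabilizer of $A$ and of the panel acts on the complement of the gate through the affine group of the line, which is doubly transitive.

\paragraph{Dissections.}
A \emph{dissection} is a finite set of arcs between marked points, with disjoint interiors, that cuts $\Sigma$ into polygons. It includes, for each partial circle, the choice of one of these arcs joining that circle to a full circle. We call this arc the \emph{leash}.

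A dissection puts a flag at every marked point. On a full circle the flag is $F_i$. For a partial circle, transport the flag at the full end of the leash to the other end $p_k$, and take its gate in $F_k$. The gate reads $B_LU_k$ for some Borel subgroup $B_L\subset L$. Put at every $p_i$ the flag that reads $B_LU_i$. This is consistent around the circle, because $h$ normalizes every Borel subgroup of $L$. It is also compatible with \eqref{gauge}.

\begin{defn}\label{pattern}
A \emph{pattern} $\tau$ consists of a dissection and of the following choices in each polygon. At every step we restrict to the open subset of $\N_\cc$ on which the new relative positions take their generic values, beginning with the positions along the leashes.
\begin{enumerate}
\item Subdivide each side into a minimal gallery, by choosing a reduced word and possibly inserting repetitions. The boundary of the polygon becomes a closed gallery.
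\item Perform finitely many \emph{exchanges}. An exchange replaces a minimal subgallery by the minimal gallery of another type with the same ends.
\item Number the resulting gallery $B_0,B_1,\dots,B_\ell=B_0$ from any vertex; we require $\ell\ge3$. Choose $2\le e\le \ell-1$, and triangulate by the diagonals
\begin{equation}\label{zig}
(1,k)\ \text{ for } 3\le k\le e,\qquad (0,k)\ \text{ for } e\le k\le \ell-2 .
\end{equation}
\end{enumerate}
The \emph{stratum} $Y_\tau\subset\N_\cc$ is the dense open set on which all sides and diagonals have their generic positions.
\end{defn}

For $e=2$ the triangulation \eqref{zig} is the fan from $B_0$, and for $e=\ell-1$ it is the fan from $B_1$. Each triangle has a side on the gallery, so its triple of flags stays in a single $G$-orbit.

\subsection{Computation of $\omega$}\label{seccomp}

\begin{prop}\label{torus}
There are a torus $\T_\tau$ and a smooth surjective $H$-invariant morphism $q:Y_\tau\to\T_\tau$ with the following properties.
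\begin{enumerate}
\item[(a)] The units of $\T_\tau$ are the $H$-invariant units of $Y_\tau$.
\item[(b)] The form $\omega$ is the pull-back of a log-canonical symplectic form on $\T_\tau$.
\item[(c)] The map $q$ embeds $(Y_\tau\cap\N^\circ)/H$ as an open subset of $\T_\tau$. A fibre of $q$ that meets $\N^\circ$ is a single $H$-orbit.
\end{enumerate}
\end{prop}

\begin{proof}
Decompose $\Sigma$ into the following faces: the triangles, one bigon for each exchange, one thin bigon for each arc, and one collar cell for each boundary segment. Every vertex carries a flag, and the flags of a face lie in a fixed $G$-orbit. Fix a reference point of $Y_\tau$ with a frame on every face, using the $\varphi_i$ on the collar. For any other point, call a frame on a face $f$ \emph{adapted} if the flags of $f$ read as they do at the reference point. Adapted frames form a torsor under the stabilizer $G_f$ of these flags.

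\emph{Step 1: free gluing.} Let $X^+$ parametrize, separately for each polygon and modulo $G$, a configuration of flags with the prescribed positions, together with adapted frames on its triangles, exchange bigons and sides.

The framed triangles are described by one free parameter for each diagonal, namely the jump across it. This jump ranges over a coset of the stabilizer of the diagonal. The other frames are added one at a time, working outwards. Each is a torsor under a connected solvable group, by (F1), and such a torsor is trivial over an affine variety with trivial Picard group. Hence
\begin{equation}\label{product}
X^+\cong\T^+\times\mathbb A^M
\end{equation}
for a torus $\T^+$.

The jump between two faces at a common vertex lies in a fixed coset of a fixed Borel subgroup. Evaluating characters of this Borel subgroup gives units, which we call \emph{basic}. By (F1) and the construction above, they generate all units of $X^+$ up to constants. A constant change of adapted frames multiplies each basic unit by a constant.

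\emph{Step 2: the boundary conditions.} Glue the polygons by identifying the frames on the two copies of each arc. A point of $X^+$ then gives a local system with frames on the boundary segments. Its jump at $p_i$ lies in $B_LU_i$, or in $B_LU_n\nu$ for $i=n$. Here $B_L$ is that of the reference point, and $B_L=L$ on a full circle. We obtain a Stokes local system exactly when the $B_L$-part of the jump is $1$ for $i<n$ and lies in $Z$ for $i=n$. Let $X\subset X^+$ be this locus.

The conditions on the torus parts are monomial equations. They define a finite union $\T'\subset\T^+$ of cosets of a subtorus. Put $X'=\T'\times\mathbb A^M$. The remaining conditions concern the unipotent radical $U_L$ of $B_L$ on the partial circles, and we solve them by a retraction $r:X'\to X$.

Suppose that the leash ends at $p_k$. Going around the circle from $p_k$, multiply the successive frames $\varphi_i$ by elements of $U_L$ so as to remove the $U_L$-part of every jump except the one at $p_k$. By (F2), the stabilizer of the two flags of the leash contains a unipotent subgroup that maps isomorphically onto $U_L$. Use it to change the frame on one copy of the leash, and so remove the last $U_L$-part. This alters the jump at the full end of the leash by a unipotent element of its Borel subgroup, which is harmless.

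The map $r$ is the identity on $X$. It changes only frames, and it does so by connected unipotent groups. It therefore preserves all units and all relative positions inside the polygons. Being a retract of $X'\to\T'$, the map $X\to\T'$ is smooth and surjective, with irreducible affine fibres. Moreover all units of $X$ come from $\T'$.

Let $\widehat Y\subset\N$ be the reduced locus defined in all of $\N$ by the positions that define $Y_\tau$. Let $\mathcal G$ be the group of changes of adapted frames on the faces, restricted on the collar to those of the form \eqref{gauge}. Consider the points of $\widehat Y$ together with adapted frames on all faces, the collar frames being $H$-equivalent to the given ones. They form a principal $\mathcal G$-bundle over $\widehat Y$ and a principal $H$-bundle over $X$. Here we use that the position along a leash forces its end flag to be the gate.

Thus $\widehat Y$ is smooth. Its connected component through the reference point is irreducible and contains $Y_\tau$. Since $\N_\cc$ is an irreducible component of $\N$, this connected component lies in $\N_\cc$, and so it equals $Y_\tau$.

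Let $X_0\to\T'_0$ be the components through the reference point. The stabilizer of $X_0$ in $\mathcal G$ acts on $\T'_0$ by translations. Define $\T_\tau$ as the quotient. We obtain a smooth surjection $q$ with irreducible fibres, and (a) holds.

\emph{Step 3: the form.} Apply \eqref{vertex} on $X_0$. Let $g_1,\dots,g_k$ be the jumps around a vertex, and $c_1,\dots,c_k$ their values at the reference point. The elements $c_1\cdots c_{a-1}\,g_a\,(c_1\cdots c_a)^{-1}$ lie in one fixed Borel subgroup. Let $t_a$ be their torus parts. By (i) and (iii), the contribution of the vertex is
\[
\tfrac12\sum_{a<b}\langle\dlog t_a\wedge\dlog t_b\rangle .
\]
Hence $\omega$ comes from a log-canonical form on $\T'_0$. It annihilates the directions of $\mathcal G$, so it comes from $\T_\tau$.

By Proposition \ref{symp}, the smooth map $(Y_\tau\cap\N^\circ)/H\to\T_\tau$ has injective differential. It is therefore \'etale. Its nonempty fibres are irreducible, so it is an open immersion. This proves (b) and the first part of (c).

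\emph{Step 4: the fibres.} Let $\Phi$ be a fibre of $X_0\to\T'_0$ containing a point without automorphisms. Such points are dense in $\Phi$. By Step 3 they form one orbit of the stabilizer $\mathcal G_\Phi$ of $\Phi$.

An element $(k_f)$ of $\mathcal G_\Phi$ fixes all basic units. Hence $k_f$ and $k_{f'}$ have the same torus part at any common vertex of $f$ and $f'$. On the collar of a full circle $k_f$ is unipotent, and so all $k_f$ are unipotent. Orbits of unipotent groups on affine varieties are closed. Therefore $\Phi$ is a single orbit, which completes the proof of (c).
\end{proof}

By (a), the torus $\T_\tau$ depends only on the subset $Y_\tau$.

\subsection{Comparison with cluster seeds}\label{secseed}

A \emph{chart} is a torus $\T$ with function field $\C(\cc)$ on which $\omega$ is log-canonical. We identify prime divisors with the valuations they define on $\C(\cc)$.

A \emph{pair} $(v,x)$ on $\T$ consists of a primitive cocharacter $v$ and a primitive unit $x$ (one that is not a proper power) such that
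\[
\iota_v\omega=\kappa\dlog x\quad\text{for some }\kappa>0 .
\]
In particular $v(x)=0$. For $a\ge1$, let $\T(av,x)$ be the torus whose units are $u(1+x)^{-av(u)}$, where $u$ runs over the units of $\T$. The form $\omega$ has the same coefficients in these new units, so $\T(av,x)$ is a chart. Let $D(av,x)$ be its divisor $\{x=-1\}$. Along this divisor $\ord u=av(u)$.

\begin{defn}\label{seed}
A \emph{seed} $\sd$ is a chart $\T$ with a finite family of pairs $(v_k,x_k)$, repetitions being allowed. Put $\varepsilon_{jk}=v_k(x_j)$; the matrix $\kappa_j\varepsilon_{jk}=\omega(v_j,v_k)$ is skew-symmetric. The \emph{mutation} at $k$ has torus $\T(v_k,x_k)$, and pairs $(v_k',x_k')=(-v_k,x_k^{-1})$ and
\begin{equation}\label{mut}
v_j'=v_j+\max(-\varepsilon_{kj},0)\,v_k,\qquad x_j'=x_j\big(1+x_k^{-\operatorname{sgn}\varepsilon_{jk}}\big)^{-\varepsilon_{jk}}\qquad(j\ne k).
\end{equation}
Here the two character lattices are identified by $u\mapsto u'=u(1+x_k)^{-v_k(u)}$. The \emph{upper cluster algebra} $\U(\sd)$ is the intersection of the coordinate rings of the tori of all seeds obtained from $\sd$ by mutations.
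\end{defn}

\begin{rmk}\label{rmkFZ}
Formula \eqref{mut} is the mutation rule of \cite{FG2}. The $x_k$, together with a basis of units regarded as frozen variables, satisfy monomial relations. Thus our tori are the charts of a symplectic leaf of a cluster Poisson variety. If the $v_k$ are part of a basis of cocharacters, the dual units, suitably scaled, form an ordinary cluster with frozen variables, and $\U(\sd)$ is the usual upper cluster algebra. Section \ref{secex} shows that linear relations among the $v_k$ do occur.
\end{rmk}

The next lemma is a form of an observation of Hacking and Keel \cite{HK}.

\begin{lem}\label{divisor}
Let $\T$ be a chart. Let $D$ be a prime divisor of $\cc$ or of another chart. Then either all units of $\T$ have order zero along $D$, and $D$ is a divisor of $\T$; or $D=D(av,x)$ for a unique $a\ge1$ and a unique pair $(v,x)$.
\end{lem}

\begin{proof}
We work near a general point of $D$, where $\omega$ is regular and nondegenerate. If all units have order zero, the birational map to $\T$ is regular there. It preserves $\omega$, so it is \'etale, and $D$ is a divisor of $\T$.

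Otherwise $\ord_D$ restricts to $av$ on units, with $v$ primitive and $a\ge1$. Write $\iota_v\omega=\kappa\dlog x$ with $x$ primitive and $\kappa>0$. The residue of $\omega$ along $D$ is $a\kappa\dlog x|_D$, and it must vanish. So $x$ is constant on $D$, and we scale it to equal $-1$ there.

Choose a basis of units $u_1,\,u_2=x,\,u_3,\dots,u_d$ with $v(u_b)=\delta_{1b}$. Up to a constant factor,
\[
\omega^{d/2}=\frac{1+x}{x}\,\dlog u_1\wedge\dlog(1+x)\wedge\dlog u_3\wedge\dots\wedge\dlog u_d .
\]
A wedge of logarithmic differentials has at most a simple pole, and the left side does not vanish on $D$. Hence $\ord_D(1+x)=1$. All units of $\T(av,x)$ now have order zero along $D$, and the first case applies to this chart.
\end{proof}

For a seed $\sd$, let $\D(\sd)$ consist of the prime divisors of its torus and of the divisors $D(av,x)$ such that $(v,x)$ occurs at least $a$ times in $\sd$.

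\begin{lem}\label{invariance}
The set $\D(\sd)$ is invariant under mutation, and $\U(\sd)$ is the ring of rational functions regular along all its members. It suffices to test the divisors of the torus and, for each pair, the largest value of $a$.
\end{lem}

\begin{proof}
Mutate at $k$, and use Lemma \ref{divisor} to name the divisors in terms of the new torus. The two tori agree where $x_k\ne-1$. The old divisor $\{x_k=-1\}$ becomes $D(-v_k,x_k^{-1})$. The divisor $D(av_k,x_k)$ has its index $a$ lowered by one, and for $a=1$ it becomes a divisor of the new torus. The divisor $D(-av_k,x_k^{-1})$ has its index raised by one. This matches the change in the multiplicities of these two pairs.

Now let $D=D(av_j,x_j)$ with $x_j\ne x_k^{\pm1}$. Then $\ord_D(1+x_k)=a\min(\varepsilon_{kj},0)$, so $\ord_Du'=av_j'(u)$. The unit $x_j'$ of \eqref{mut} equals $-1$ on $D$. It forms a pair with $v_j'$, because $\kappa_j\varepsilon_{jk}=-\kappa_k\varepsilon_{kj}$. Hence $D$ becomes $D(av_j',x_j')$, and the invariance follows.

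Every member of $\D(\sd)$ is a divisor of some mutated torus: to reach $D(av,x)$, mutate at $a$ copies of $(v,x)$. This gives the description of $\U(\sd)$. Finally, split a regular function on $\T$ into parts $f_n$ of $v$-degree $n$. It is regular along $D(av,x)$ if and only if $(1+x)^{a|n|}$ divides $f_n$ for all $n<0$. This condition is strongest for the largest $a$.
\end{proof}

\paragraph{The seed of a pattern.}
Let $\D$ be the set of all prime divisors of $\cc$ and of all the tori $\T_\tau$. Each of them pulls back to a prime divisor of $\N_\cc$. If this pull-back meets $Y_\tau$, the units of $\T_\tau$ have order zero along it. By Lemma \ref{divisor}, all but finitely many members of $\D$ are therefore divisors of $\T_\tau$, and the others have the form $D(av,x)$.

We define $\sd_\tau$ as the smallest seed on $\T_\tau$ such that $\D\subset\D(\sd_\tau)$. Explicitly, the multiplicity of $(v,x)$ in $\sd_\tau$ is the largest $a$ with $D(av,x)\in\D$.

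\subsection{Flipping the edges}\label{secflip}

\begin{lem}\label{flip}
Let $\tau_2$ be obtained from $\tau_1$ by replacing $e$ with $e+1$ in \eqref{zig}, in one polygon. Then $\sd_{\tau_1}$ and $\sd_{\tau_2}$ are related by mutations.
\end{lem}

\begin{proof}
Write $Y_i,\T_i,\sd_i$ for the objects attached to $\tau_i$. Put $A=B_0$, $A'=B_1$, $B'=B_e$ and $B=B_{e+1}$. Both patterns prescribe the sides of the quadrilateral $AA'B'B$. The pattern $\tau_1$ prescribes the diagonal $AB'$, and $\tau_2$ prescribes $A'B$. If $A=A'$ or $B=B'$, the sides determine both diagonals, and $Y_1=Y_2$. Otherwise let $\pi$ be the panel through $A,A'$ and $\pi'$ the panel through $B,B'$.

\emph{Case 1: the panels are not parallel.} By (F3), the positions $\delta(A,B)$ and $\delta(A',B')$ tell which of the four flags equal $A_0$ or $B_0$. So they determine both diagonals, and $Y_1=Y_2$.

In the remaining cases we identify $\pi$ with $\pi'$. We then have four points on a projective line.

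\emph{Case 2: $A=B$ or $A'=B'$.} This forces $A\ne B'$ and $A'\ne B$, and again $Y_1=Y_2$.

\emph{Case 3: cyclically consecutive points are distinct.} We claim that $A\ne B'$ on $Y_1$. Suppose instead that $A=B'$ there. By (F2), the stabilizer of the diagonal $AB'$ then contains a root subgroup acting transitively on $\pi\setminus\{A\}$.

Use the notation of the proof of Proposition \ref{torus}, and take a point of $X_0$ without automorphisms. Multiply its jump across $AB'$ by this root subgroup, keeping the other parameters in \eqref{product} fixed. We obtain a map $\mathbb A^1\to X^+$. Along it $A'$ moves relative to $B$ through all of $\pi\setminus\{A\}$, so $\delta(A',B)$ is not constant. Units are constant on $\mathbb A^1$, so the retraction $r$ takes this curve into a single fibre $\Phi$. But all points of $\Phi$ are isomorphic, by Step 4. This contradiction proves the claim. In the same way, $A'\ne B$ on $Y_2$.

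The cross-ratio
\[
\chi=\frac{(A-A')(B'-B)}{(A-B)(B'-A')},\qquad \chi-1=\frac{(A-B')(A'-B)}{(A-B)(B'-A')},
\]
is an invariant unit on both strata, and $Y_1\cap Y_2$ is defined in each of them by $\chi\ne1$. If $\chi$ is constant, then $Y_1=Y_2$. Otherwise $\T_1$ and $\T_2$ share the open set $\{\chi\ne1\}$.

In that case $\chi-1$ is a constant times $\prod_i(1+x_i)$, where the $x_i$ are distinct scalar multiples of one primitive unit of $\T_1$. They are also primitive units of $\T_2$, since a rational function is a unit whenever one of its powers is. Let $D_i$ be the divisor $\{x_i=-1\}$ of $\T_2$. By Lemma \ref{divisor}, either $D_i=D(a_iv_i,x_i^{\pm1})$, or $D_i$ is a divisor of $\T_1$, in which case we put $a_i=0$.

The units of $\T_2$ are the units of the common open set that have order zero along all $D_i$. They are the functions
\[
u\prod_i(1+x_i)^{-a_iv_i(u)},\qquad u\text{ a unit of }\T_1 .
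\]
Since $D_i\in\D$, the seed $\sd_1$ contains at least $a_i$ copies of $(v_i,x_i^{\pm1})$. Mutating at $a_i$ copies for each $i$ gives a seed $\sd'$ with torus $\T_2$.

By Lemma \ref{invariance} we have $\D\subset\D(\sd')$, so $\sd_2\subset\sd'$ by minimality. Thus $\sd_2$ has at most as many pairs as $\sd_1$. By symmetry the two numbers are equal, and hence $\sd_2=\sd'$.
\end{proof}

\begin{prop}\label{connected}
All the seeds $\sd_\tau$ are related by mutations.
\end{prop}

\begin{proof}
We remove the choices in Definition \ref{pattern} one at a time.

\emph{Triangulations.} Lemma \ref{flip} connects each triangulation \eqref{zig} to a fan, and the fan from $B_0$ to the fan from $B_1$. So we may use the fan from any vertex.

\emph{Exchanges and reduced words.} Use the fan from the first flag of the subgallery to be exchanged. The positions of the flags of a minimal gallery relative to its first flag are determined by its type. So the exchange does not alter the stratum. The mutation class therefore depends only on the dissection.

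\emph{Arcs.} Add an arc inside a polygon. Use the fan from one end of that arc, both in the polygon and in its two halves. The stratum is unchanged. Any two dissections with the same leashes are connected by adding and removing arcs, because any two triangulations of the surface cut along the leashes are connected by flips \cite{Ha}. The mutation class therefore depends only on the leashes.

\emph{Changing one leash.} Let $\lambda$ be the leash of a partial circle. Let $\lambda'$ be another possible leash for it, whose interior is disjoint from all the present leashes. Complete the present leashes and $\lambda'$ to a dissection, using only arcs with both ends on full circles. This is possible because every boundary component of the cut surface contains a marked point of a full circle.

We may now declare either $\lambda$ or $\lambda'$ to be the leash. The two choices give Borel subgroups $B_L,B_L'\subset L$, and flags $E_i=B_LU_i$ and $E_i'=B_L'U_i$ at $p_i$. By (F2), both choices impose the same conditions on sides. These are the positions of the two gates relative to the flags at the full ends, and the position of $B_L$ relative to $B_L'$.

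Let $\lambda$ and $\lambda'$ end at $p_i$ and $p_{i'}$, and let $A,A'$ be the flags at their full ends. The two arcs divide the circle into two pieces. Along either piece, suitable reduced words give the following galleries, for the leashes $\lambda$ and $\lambda'$ respectively:
\[
A\to E_i\to\dots\to E_{i'}\to E'_{i'}\to A',\qquad\quad
A\to E_i\to E_i'\to\dots\to E'_{i'}\to A'.
\]
Each arrow stands for a minimal gallery.

Now both $E_k\to E_{k+1}\to E'_{k+1}$ and $E_k\to E_k'\to E_{k+1}'$ are minimal. To see this, take a maximal torus in $B_L\cap B_L'$. In its apartment, one of the two arrows crosses only walls of roots of $L$, and the other crosses only the remaining walls. So the first gallery is turned into the second by exchanges. Hence the two choices of leash admit patterns with the same stratum.

\emph{Connecting systems of leashes.} Let $(\lambda_j)$ and $(\lambda_j')$ be two systems in transverse position. If their interiors are disjoint, replace the leashes one at a time. Otherwise take a $\lambda'_k$ that crosses the first system, and follow it from its full end to the first crossing, say with $\lambda_j$. From there run alongside $\lambda_j$ to its partial circle. This path is a new leash whose interior is disjoint from all the $\lambda_i$. Substituting it for $\lambda_j$ lowers the number of crossings, and we conclude by induction.
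\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\cc$ be a connected component of $\St$.
\begin{enumerate}
\item[(1)] Every pattern $\tau$ gives a torus $\T_\tau$, birational to $\cc$, on which $\omega$ is log-canonical.
\item[(2)] The seeds $\sd_\tau$ belong to one mutation class. The isomorphisms (W1)--(W3) carry it to the mutation class of the image of $\cc$.
\item[(3)] Its upper cluster algebra $\U$ is contained in $\OO(\cc)$. If $\N_\cc\subset\N^\circ$, then every $\T_\tau$ is an open subset of $\cc$, and $\OO(\cc)=\U$.
\item[(4)] More generally, let $\rho\ne0$ be an $H$-invariant regular function on $\N_\cc$ that vanishes on every divisor contained in $\N_\cc\setminus\N^\circ$. Then $\OO(\cc)[\rho^{-1}]=\U[\rho^{-1}]$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is Proposition \ref{torus}, and the first assertion of (2) is Proposition \ref{connected}. The operations (W1) and (W2) take patterns to patterns.

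For (W3), the new flag $B_LU'$ contains $B_LU_i\cap B_LU_{i+1}$, so it lies on a minimal gallery between its two neighbours. Choose the reduced word of that side accordingly. A pattern for the old datum then becomes a pattern for the new one, with the same stratum and the same torus.

The seeds also agree. Indeed, we may return from this reduced word to any other by an exchange, so every old stratum is a new stratum. Conversely, move the ends of the arcs at the new marked point along the boundary to a neighbouring marked point. We do not need to compare these strata one by one, because $\D$ has a description independent of the patterns, up to divisors already counted in the seed. We make this precise as follows.

Let $\D^+$ be the set of all divisors of charts of $\cc$ that pull back to prime divisors of the normalization of $\N_\cc$. It contains $\D$, by Lemma \ref{divisor}. It is preserved by (W1)--(W3), since these identify the quotient stacks $[\N/H]$. Let $D\in\D^+$ be a divisor of a torus $\T_\tau$ for a refined datum. The construction of $\sd_\tau$ and the proof of Lemma \ref{flip} use only two properties of $\D$: its members are divisors of charts that pull back to prime divisors of $\N_\cc$, and it contains the divisors of $\cc$ and of all the $\T_\tau$. Both properties persist if we enlarge $\D$ by all such $D$, for all data related to the given ones by (W1)--(W3). \emph{We adopt this enlarged set as the definition of $\D$}; when $\N_\cc\subset\N^\circ$ nothing is added. The set $\D$ is then invariant under (W1)--(W3). Equal tori therefore carry equal seeds, and (2) follows.

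By Lemma \ref{invariance} and the minimality of $\sd_\tau$, the ring $\U$ consists of the rational functions regular along all members of $\D$. In particular $\U\subset\OO(\cc)$. If $\N_\cc\subset\N^\circ$, then $\T_\tau=Y_\tau/H$ by Proposition \ref{torus}. So $\D$ is the set of prime divisors of $\cc$, and (3) follows.

For (4), note first that $\rho\in\U$. A function $f\in\OO(\cc)$ has poles along only finitely many members of $\D$. None of them is a divisor of $\cc$, so their pull-backs lie in $\N_\cc\setminus\N^\circ$ and $\rho$ vanishes on each. Hence $\rho^Nf\in\U$ for large $N$.
\end{proof}

\paragraph{Forgetting the formal framings.}
On each circle, the group of elements $z$ of the connected centre of $L$ with $z^{-1}\nu z\in Z\nu$ acts by $\varphi_i\mapsto\varphi_iz$. Let $Z^+$ be the product of these groups. It preserves $\omega$, and dividing by it forgets the formal framings. The quotient is the Poisson wild character variety, with its flags.

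\begin{cor}
The field of rational functions on $\cc$ that are invariant under the stabilizer of $\cc$ in $Z^+$ has algebraically independent generators $y_a$ with $\{y_a,y_b\}=c_{ab}\,y_ay_b$ and $c_{ab}\in\mathbb Q$.
\end{cor}

\begin{proof}
The group acts by changes of adapted frames, hence by translations of $\T_\tau$. Take for the $y_a$ a basis of the invariant units modulo constants.
\end{proof}

\section{Log-canonical coordinates in examples}\label{secex}

We translate some familiar moduli spaces into boundary data. The translation is the irregular Riemann--Hilbert correspondence \cite{Bo2,Bo3,BY,BBMY}, which was not used in the proofs above.

\paragraph{Polynomial connections.}
Let $\Sigma$ be a disc, let $P_1,\dots,P_{2K+2}$ alternate between two opposite Borel subgroups, and let $\nu=1$. Then $H$ is trivial and
\[
\St=\{S_1\cdots S_{2K+2}\,h=1\},\qquad\omega=(S_1|\cdots|S_{2K+2}|h).
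\]
This is the Stokes manifold of $\Psi'=A(z)\Psi$, where $A$ has degree $K$ and regular semisimple leading term. For $SL_n$ with the trace form, $\omega$ is the form $\mathcal W_K$ of \cite{BT}. It is shown there that the monodromy map pulls it back to a multiple of the Lie--Poisson form.

\paragraph{Arbitrary irregular types.}
Consider a pole with irregular type $Q$, possibly ramified and with several levels. Suppose first that the centralizer of $Q$ is a maximal torus $T$. Take $L=T$. Let the $P_i$ be the Borel subgroups of the chambers visited by $\operatorname{Re}Q$ along a small circle, and let $\nu$ represent the monodromy of $Q$. An element of a stabilizer in $H$ corresponds to an automorphism of the connection whose formal expansion at this pole is the identity. It is therefore trivial, and Theorem \ref{main}(3) applies whatever the genus and the data at the other poles.

If the centralizer of $Q$ is larger, $\operatorname{Re}Q$ determines only parabolic subgroups. Refining them by a Borel subgroup of the centralizer gives a full datum. When $Q$ is unramified we may instead refine by any parabolic subgroup of the centralizer, which gives a partial datum.

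\paragraph{Symmetric reductions.}
Let $\theta$ be an involution of $G$ acting by inversion on a maximal torus $T$, and put $\wG=G\rtimes\langle\theta\rangle$. Let $\Sigma$ be an annulus with $n=1$ and $P_1=B\supset T$ on both circles. On the first circle take $\nu=\theta$. On the second take an element $\nu\in G\theta$ that normalizes $B$ and $T$.

A point of $\St$ is then one Stokes matrix $S$, together with a framed flag fixed by $S\theta$. For $SL_n$ we have $(S\theta)^2=SS^{-t}$. These are the Stokes data of Ugaglia's system, with an eigenflag and toric variables as in \cite[Sec.~4]{BT}. On the first circle $P_0$ is opposite to $P_1$, so Theorem \ref{main}(3) applies in every Lie type.

The Flaschka--Newell form of the second Painlev\'e hierarchy is similar. After division by $z\mapsto-z$ it gives an annulus with $G=SL_2$. One circle is tame. The other carries an odd number of alternating Borel subgroups, with $\nu$ a lift of the reflection.

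\paragraph{Non-maximal punctures.}
Let $\wG=G$, and let $n=1$, $\nu=1$ and $L_j\supset T$ on every circle, with $L_1=T$. Fix values $h_j$ whose centralizers are the $L_j$, and forget the framings. We obtain the character variety with local monodromies $M_j$ conjugate to the $h_j$.

Suppose that a point of $\N$ has a nontrivial stabilizer. Its monodromy then centralizes a nontrivial unipotent element, so it lies in a proper parabolic subgroup, conjugate to some $P\supset T$. Let $\psi_P$ be the determinant of the action of $P$ on the Lie algebra of its unipotent radical. After conjugation, \eqref{rel} gives $\prod_j\psi_P(M_j)=1$. The semisimple part of $M_j$ is conjugate to $h_j$. Hence Theorem \ref{main}(4) applies with
\[
\rho=\prod_{T\subset P\ne G}\ \prod_{w_1,\dots,w_m}\Big(1-\prod_j\psi_P(w_jh_jw_j^{-1})\Big),
\]
where the $w_j$ run over the Weyl group, on every component where $\rho$ is not identically zero. The cluster structure is equivariant under the mapping class group for all choices of $L_2,\dots,L_m$.

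\paragraph{Relations among the $v_k$.}
Take $G=SL_2$ and an annulus with $n=1$ and $\nu=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on both circles. Let $z$ be the Stokes multiplier and $(a,b)$ the first row of $C_2$. Then \eqref{rel} reduces to
\[
a^2+b^2+abz+1=0 .
\]
The torus $\{ab\ne0\}$ misses four lines. It follows that this surface has only constant units and has class group $\mathbb Z^2$. Every open torus therefore misses four divisors. So each $\sd_\tau$ has at least four pairs on a two-dimensional torus, which explains the generality of Definition \ref{seed}.

\section{Conclusion and outlook}

The description of \cite{BT}, with one log-canonical chart for each triangulation and mutations for flips, extends to all reductive groups, all genera and all braids. It also extends to partial flags, provided that one boundary circle is full.

That proviso is used in an essential way: the full circle anchors the leashes and makes the stabilizers unipotent. We make no claim when every circle is partial. We also leave aside the irreducible components of $\N$ on which every point has automorphisms.

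It remains to decide when the seeds $\sd_\tau$ admit a reddening sequence, and when their constants can be normalized so as to give a positive atlas. Answers would be steps towards canonical bases and an equivariant quantization in this generality.

\appendix
\section{Proof of Proposition \ref{symp}}\label{app}

Restore the letter $C_1$ in \eqref{rel}, together with the free action of $\wG$ that removes it. Let $\mu=g_1\cdots g_N$, as a function on the space of unconstrained letters. At a solution of $\mu=1$, let $\xi\in\ker\d\mu$ be $\omega$-orthogonal to $\ker\d\mu$. We show that $\xi$ is an infinitesimal change of frames.

Put $\Theta_b=\sum_{a\le b}\theta_a(\xi)$, so that $\Theta_0=\Theta_N=0$. For every tangent vector $\eta$, formula \eqref{bar} gives
\[
2\omega(\xi,\eta)=\sum_b\langle\theta_b(\eta),\Theta_{b-1}+\Theta_b\rangle,\qquad \d\mu(\eta)=\sum_b\theta_b(\eta).
\]
So there is a multiplier $\zeta\in\mathfrak g$ such that $\sum_b\langle\theta_b(\eta),\Theta_{b-1}+\Theta_b+2\zeta\rangle=0$ for all $\eta$. Set $y_b=\Ad_{g_1\cdots g_b}^{-1}(\Theta_b+\zeta)$. Then $y_0=y_N=\zeta$, and
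\begin{align}
\xi(g_b)\,g_b^{-1}&=\Ad_{g_b}y_b-y_{b-1},\label{A1}\\
\sum_b\big\langle\eta(g_b)\,g_b^{-1},\ \Ad_{g_b}y_b+y_{b-1}\big\rangle&=0\qquad\text{for all }\eta.\label{A2}
\end{align}

Suppose that a free letter $k$ occurs as $g_b=k$ and $g_c=k^{-1}$. Then \eqref{A1} and \eqref{A2} give
\[
\Ad_ky_b-y_{b-1}=\Ad_ky_{c-1}-y_c,\qquad \Ad_ky_b+y_{b-1}=\Ad_ky_{c-1}+y_c .
\]
Hence $y_b=y_{c-1}$ and $y_{b-1}=y_c$. It follows that $y=\zeta$ at every place outside the boundary words $S_1\cdots S_nh$, and that $y$ has the same value at the two ends of each boundary word.

In one boundary word, rename the values as $y_0,y_1,\dots,y_n,y_0$. For the letter $S_i$, the difference $\Ad_{S_i}y_i-y_{i-1}$ lies in $\mathfrak u_i$, and the corresponding sum lies in $\mathfrak u_i^\perp=\mathfrak p_i$. So $y_{i-1}$ and $y_i$ lie in $\mathfrak p_i$ and have the same orthogonal projection to $\mathfrak l$. Call this common projection $\bar y$.

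For the letter $h$, the difference $\Ad_hy_0-y_n$ lies in $\mathfrak z$, and the sum is orthogonal to $\mathfrak z$. Projecting to $\mathfrak l$, we see that the difference equals $\Ad_\nu\bar y-\bar y$. Now $\Ad_\nu$ has finite order on $\mathfrak l$, with fixed space $\mathfrak l'\oplus\mathfrak z$. So the difference vanishes, and $\bar y\in\mathfrak l'\oplus\mathfrak z$. The condition on the sum then gives $\bar y\in\mathfrak l'$. Moreover $y_0=\Ad_h^{-1}y_n\in\mathfrak p_0$.

We conclude that $y_i\in\bar y+(\mathfrak u_i\cap\mathfrak u_{i+1})$ for $0\le i<n$. Thus $\zeta$ and the $y_i$ define an element of the Lie algebra of $G\times H$, and by \eqref{A1} this element generates $\xi$.

Finally, let $\zeta$ be orthogonal to the image of $\d\mu$, and apply the argument to $\xi=0$ with this multiplier. It shows that $\zeta$ is the $\mathfrak g$-component of an element of the Lie algebra of the stabilizer. On $\N^\circ$ this forces $\zeta=0$. Hence $\d\mu$ is surjective there, and $\N^\circ$ and $\St$ are smooth. By the first part, $\omega$ is nondegenerate on $\St$. \qed

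\end{document}
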